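\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\L{\Lambda}
\def\P{\mathcal{P}}
\def\G{\mathcal{G}}
\def\D{\mathcal{D}}
\def\C{\mathcal{C}}
\def\K{\mathcal{K}}

\begin{document}

\title[Steklov isospectral metrics are dense]{The Steklov spectrum does not determine the interior for a dense set of metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact connected manifold with boundary, of dimension at least three, and take finitely many other such manifolds with the same boundary. We prove that, for a dense set of smooth metrics on $M$, each of the other manifolds carries a smooth metric with exactly the same Steklov spectrum and with arbitrarily large volume. In particular, every smooth metric is a limit of metrics that are not determined by their Steklov spectrum.
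\end{abstract}

\maketitle

\section{Introduction}

On a compact Riemannian manifold $(M,g)$ with boundary, the Dirichlet-to-Neumann operator $\L$ sends a boundary function to the outward normal derivative of its harmonic extension. Its eigenvalues $0=\sigma_0<\sigma_1\leq\sigma_2\leq\cdots$ form the Steklov spectrum. One of the main questions about this spectrum is how much of $(M,g)$ it determines; see the surveys \cite{GP,CGGS}. In dimension at least three the operator $\L$ itself determines the manifold and the metric, by the recent solution of the anisotropic Calder\'on problem \cite{O,CFKU}.

The spectrum is known to carry a good deal of information. It determines the number and lengths of the boundary curves of a surface \cite{GPPS}, and it distinguishes the ball among domains in $\R^3$ with connected boundary \cite{PS}. When the boundary is Anosov with simple length spectrum, Florentin \cite{F} showed that it determines the boundary jet of a conformal factor, and hence any analytic conformal factor. In the other direction, Steklov isospectral manifolds have been obtained from cylinders over Laplace isospectral manifolds \cite{CEG}, and from Sunada's method and torus actions \cite{GHW}. Hu, Shi and Tang \cite{HST} recently used Sunada's method to find isospectral convex plane domains. All of these examples have a very special structure.

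For metrics without such structure, two kinds of flexibility are known. Jammes \cite{J}, following Colin de Verdi\`ere \cite{CV}, prescribed any finite part of the spectrum in dimension at least three. Also, manifolds that are isometric near the boundary have spectra differing by $O(j^{-\infty})$; see \cite{GPPS,CGH}. Neither statement gives equality of all eigenvalues. The generic theory of Uhlenbeck \cite{U}, carried over to the Steklov problem by Wang \cite{W}, likewise treats finitely many eigenvalues at a time. It shows that multiple eigenvalues disappear under a small perturbation, and it is natural to ask whether isospectrality is confined to equally special metrics.

In this paper we control the whole spectrum at once, starting from an arbitrary metric. Our main result is the following.

\begin{thm}[Main Theorem]
Let $M,M_1,\dots,M_\ell$ be smooth compact connected manifolds of dimension $n\geq3$ whose boundaries are nonempty and mutually diffeomorphic. There is a $C^\infty$-dense set of smooth metrics $g$ on $M$ for which each $M_\alpha$ carries a smooth metric $g_\alpha$ with these properties:
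\begin{enumerate}
\item $\sigma_j(M_\alpha,g_\alpha)=\sigma_j(M,g)$ for all $j\geq0$.
\item $(M_\alpha,g_\alpha)$ and $(M,g)$ are isometric near their boundaries.
\item The $\ell+1$ volumes are distinct, and those of the $g_\alpha$ exceed any bound fixed in advance.
\end{enumerate}
\end{thm}

Thus there is no nonempty open set of metrics, on any such manifold, whose members are determined by their Steklov spectrum. Even when the metric near the boundary is given, the spectrum does not determine the volume, the fundamental group or the orientability. For example, if $N$ is any closed connected $n$-manifold, there are metrics on the ball $\mathbb B^n$, arbitrarily close to the Euclidean one, that are isospectral to metrics on $\mathbb B^n\#N$. Manifolds of different volume have different Dirichlet spectra, so the theorem answers Open Question 9.5 of \cite{CGGS} in every dimension $n\geq3$. The more precise Theorem \ref{precise} allows us to prescribe the boundary metric and, when $M_\alpha=M$, to keep all the metrics in one conformal class. Hence the analytic uniqueness in \cite{F} has no smooth counterpart. We do not know whether the dense set can be taken residual.

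The difficulty is that we must solve infinitely many equations, while the gaps between eigenvalues may be arbitrarily small. We do not try to move the eigenvalues of one manifold onto those of another. Instead we multiply all the metrics by the \emph{same} conformal factor near the boundary. The difference between corresponding eigenvalues is then essentially a quadratic form in the interior values of the eigenfunctions. The common factor lets us prescribe finitely many interior moments of every high eigenfunction, and we choose these moments so that the form vanishes.

Two more ingredients are needed. The first is a quantitative substitute for generic simplicity: a small perturbation breaks the spectrum into well separated groups of bounded size, while hardly changing the eigenfunctions in the interior. Our use of random perturbations here is in the spirit of the level spacing estimates of Dietlein and Elgart \cite{DE}. The second is a way to give the quadratic form a convenient shape on any of the manifolds $M_\alpha$. It uses thin conducting tubes, an idea we take from Camar-Eddine and Seppecher \cite{CS} and from the graph constructions of \cite{CV}.

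The article is organized as follows. Section 2 contains the variation formulas, the construction of the interiors, and two lemmas on eigenfunctions. In Section 3 we define and estimate the conformal factors (Section 3.1), separate the eigenvalues (Section 3.2), and match the spectra by a fixed point argument (Section 3.3).

\section{Preliminary Lemmas}

All manifolds are as in the Main Theorem, functions are real, and $\Delta=\operatorname{div}\nabla$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2$ of the hypersurface in question, or to the corresponding operator norm. We write $v\otimes w$ for the operator $f\mapsto\langle f,w\rangle v$.

Let $y$ be the distance to $\partial M$, so that $g=dy^2+h_y$ in collar coordinates $(x,y)$. We call $g$ \emph{admissible} if, near $y=0$, the family $h_y$ is either real analytic in $(x,y)$ or independent of $y$. Admissible metrics are dense: approximate $h_y$ by an analytic family and patch with a cutoff.

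Fix an admissible $g$, and let $\phi_j$ be an orthonormal basis of eigenfunctions of $\L$. Let $\P f$ be the harmonic extension of $f$, and put $\P(y)f=\P f(\cdot,y)$. We use two standard facts about the classes $\Psi^s=\Psi^s_{1,0}(\partial M)$; see \cite[Ch.~7, \S\S11--12]{T1} and \cite[Ch.~XII]{T2}.
\begin{enumerate}
\item[(F1)] $\L\in\Psi^1$ is self-adjoint with principal symbol $|\xi|$, and so $j\leq C(1+\sigma_j)^{n-1}$. If $\beta$ ranges over a bounded set in the symbol class $S^s(\R)$, then $\beta(\L)$ is bounded in $\Psi^s$. Its symbol is $\beta(|\xi|)$ up to an error bounded in $S^{s-1}$.
\item[(F2)] For integers $i,N\geq0$ and $y>0$ in a collar, $y^N\partial_y^i\P(y)$ is bounded in $\Psi^{i-N}$. Its symbol is $y^N(-|\xi|)^ie^{-y|\xi|}$ up to an error bounded in $S^{i-N-1}$.
\end{enumerate}
Let $\mathcal V$ be the space of finite linear combinations of the $\phi_j$ with $j\geq1$. Admissibility is used only in the next lemma.

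\begin{lemma}\label{source}
For every sufficiently small $y_0>0$ and all $v\in\mathcal V$, there is a smooth harmonic function $G_v$ on $\{y\leq y_0\}$ with $G_v=0$ and $\partial_yG_v=v$ at $y=0$. The bound on $y_0$ does not depend on $v$.
\end{lemma}

\begin{proof}
We may take $v=\phi_j$. Put $u=\P v$ and $\sigma=\sigma_j$.

In the analytic case we add variables, as in \cite{BL}. The function $e^{\sigma s}\cos(\sigma s')u$ is harmonic on $M\times\R^2$ and is annihilated by $\partial_y+\partial_s$ on the boundary. This elliptic boundary problem does not involve $\sigma$. Its solutions are analytic up to the boundary \cite[\S6.7]{M}, and by Baire's theorem the radius of convergence is bounded below independently of the solution. Thus all $\phi_j$ extend holomorphically to one complex neighborhood of $\partial M$. The linear Cauchy--Kovalevskaya theorem \cite[\S9.4]{H} then gives $G_v$ on a collar independent of $j$.

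If $g$ is a product on $\{y\leq y_1\}$, expand $v=\sum c_ie_i$ in Laplace eigenfunctions of $\partial M$ with eigenvalues $\kappa_i^2$. Then
\[
u=\sum c_i(\cosh\kappa_iy-\sigma\kappa_i^{-1}\sinh\kappa_iy)e_i,
\]
so $\sum c_i^2e^{2\kappa_iy_1}<\infty$. We take $G_v=\sum c_i\kappa_i^{-1}\sinh(\kappa_iy)e_i$ for $y<y_1$.
\end{proof}

Fix such a $y_0$, with $\{y\leq3y_0\}$ a collar. Put $\Sigma=\{y=y_0\}$ and $\C=\{y\leq y_0/2\}$. From now on $\psi$ denotes a smooth function supported in $\C$, vanishing on $\partial M$, with $|\psi|\leq1/2$. The metric
\[
g_\psi=(1+\psi)^{2/(n-2)}g
\]
has the same boundary measure as $g$, and its Dirichlet energy is $\int(1+\psi)|\nabla u|^2dV$. Here and below, $\nabla$, $\Delta$ and $dV$ refer to $g$.

We write $\P_\psi$, $\L_\psi$ and $\sigma_j(\psi)$ for the objects attached to $g_\psi$, and put $Q_\psi f=\P_\psi f|_\Sigma$. For a finite measure $\rho$ on $\Sigma$, let $\G_\psi\rho$ be the solution of $-\operatorname{div}((1+\psi)\nabla u)=\rho$ that vanishes on $\partial M$. The subscript is dropped when $\psi=0$.

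Let $v\in\mathcal V$, and continue $G_v$ into $\{y\geq y_0\}$ by solving the Dirichlet problem. The result equals $\G\rho_v$ for a smooth function $\rho_v$ on $\Sigma$. Green's formula gives
\begin{equation}\label{rho}
Q^*\rho_v=v,\qquad \int_\Sigma\rho_v=\int_{\partial M}v=0.
\end{equation}
Finally, for $w\in C^\infty(\C)$ define the boundary function $B_\psi w$ by
\[
\langle B_\psi w,f\rangle=\int\psi\,\nabla w\cdot\nabla\P f\,dV.
\]

\begin{lemma}[Variation formulas]\label{var}\leavevmode
\begin{enumerate}
\item $\L_\psi-\L=B_\psi\P_\psi$ and $Q_\psi^*\rho=Q^*\rho-B_\psi\G_\psi\rho$.
\item If $\psi=\Delta^{r-1}V$ with $V$ supported in $\C\setminus\partial M$, then
\[
\langle B_\psi w,f\rangle=\int V\,D_{r,w}\P f\,dV.
\]
Here $D_{r,w}$ is a differential operator of order $r$. Its coefficients are linear in the derivatives of $w$ of order less than $2r$, and its leading part is $2^{r-1}\nabla^rw\cdot\nabla^r$.
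\item Let $S$ be a small symmetric operator on $L^2(\Sigma)$. Adding $\langle Su|_\Sigma,u|_\Sigma\rangle$ to the energy changes $\L_\psi$ into
\[
\L_\psi+Q_\psi^*S(1+\Gamma_\psi S)^{-1}Q_\psi,\qquad\text{where }\Gamma_\psi\rho=\G_\psi\rho|_\Sigma.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), test the equation for $\P_\psi f$ against $\P f'$, and test the equation for $\G_\psi\rho$ against $\P_\psi f-\P f$.

For (2), put $D_{1,w}=\nabla w\cdot\nabla$ and $D_{r+1,w}=[\Delta,D_{r,w}]$. If $U$ is harmonic, then $\Delta^{r-1}(\nabla w\cdot\nabla U)=D_{r,w}U$. Now integrate by parts.

For (3), the minimizer with boundary value $f$ satisfies $u=\P_\psi f-\G_\psi S(u|_\Sigma)$. Hence $u|_\Sigma=(1+\Gamma_\psi S)^{-1}Q_\psi f$, and we test against $\P_\psi f'$.
\end{proof}

Next we show that any interior can imitate that of $M$, with a prescribed small correction. Let $T$ be the Dirichlet-to-Neumann operator of $(\{y\geq y_0\},g)$, acting on $\Sigma$.

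\begin{prop}[Interiors]\label{fill}
Let $(M',g')$ agree with $(M,g)$ on $\{y\leq3y_0\}$. Let $\mathcal S$ be a compact subset of a finite-dimensional space of symmetric finite rank operators on $L^2(\Sigma)$ that annihilate constants. Let $\epsilon>0$.

For every sufficiently small $t>0$ there is a continuous family $(g'_S)_{S\in\mathcal S}$ of smooth metrics on $M'$ with the following properties. They are conformal to $g'$, they equal $g$ on $\{y\leq2y_0\}$, and their volumes are as large as we wish. The Dirichlet-to-Neumann operators $T'_S$ of $M'\setminus\{y<y_0\}$ satisfy
\[
\|T'_S-T-tS\|\leq\epsilon t.
\]
\end{prop}

\begin{proof}
Put $\Sigma'=\{y=2y_0\}$ and $\Omega=\{y_0\leq y\leq2y_0\}$. Let $Q':L^2(\Sigma)\to L^2(\Sigma')$ be harmonic extension in $M$ followed by restriction. It fixes constants, and it is injective by unique continuation. So $Q'^*$ maps the smooth functions of mean zero onto a dense set of functions of mean zero.

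We can therefore choose $\tilde S$ on $\Sigma'$, linearly in $S$, with a smooth symmetric kernel, such that $\tilde S1=0$ and $\|Q'^*\tilde SQ'-S\|\leq\epsilon/3$. Add $t\langle\tilde Su,u\rangle$ to the energy on $\{y\geq y_0\}$, and let $T_S$ be the resulting operator on $\Sigma$. By Lemma \ref{var}(3), $\|T_S-T-tS\|\leq\epsilon t/2$ for small $t$. Fix such a $t$. We shall approximate $T_S$ in norm.

By the Douglas formula \cite{D}, the energy of a harmonic function on $\{y\geq2y_0\}$ is $\frac12\iint J(x,x')(u(x)-u(x'))^2$, integrated over $\Sigma'\times\Sigma'$. The kernel $J$ is bounded below by a positive constant, by Hopf's lemma and Harnack's inequality. Thus $\langle T_Sf,f\rangle$ is the minimum of
\begin{equation}\label{jump}
\int_\Omega|\nabla u|^2+\frac12\iint(J-t\tilde S)(x,x')\,(u(x)-u(x'))^2
\end{equation}
over $u$ with $u|_\Sigma=f$. We may assume $J-t\tilde S\geq c>0$.

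We now make three successive approximations. In each one the minimum converges for every smooth $f$. The arguments also apply along convergent sequences in $\mathcal S$, so the convergence is uniform in $S$.

\emph{A finite network.} Take a maximal $h$-separated set $\{x_i\}\subset\Sigma'$, with Voronoi cells $A_i$ and discs $D_i$ of radius $h/4$. Put
\[
J_h=\min(J,1/h)-t\tilde S,\qquad c_{ij}=\iint_{A_i\times A_j}J_h>0.
\]
For $u\in H^1(\Omega)$ equal to a constant $u_i$ on each $D_i$, consider
\begin{equation}\label{net}
\int_\Omega|\nabla u|^2+\sum_{i<j}c_{ij}(u_i-u_j)^2.
\end{equation}
The sum equals $\frac12\iint J_h(\bar u(x)-\bar u(x'))^2$, where $\bar u=u_i$ on $A_i$.

A smooth $u$ can be made constant near each $D_i$ by changing it on a set of volume $O(h)$, keeping its gradient bounded. Then $\bar u=u+O(h)$. Since $J_h=O(1/h)$, the energy \eqref{net} tends to \eqref{jump} as $h\to0$. Conversely, the trace and Poincar\'e inequalities at scale $h$ give $\|\bar u-u\|^2_{L^2(\Sigma')}\leq Ch\int_\Omega|\nabla u|^2$. Weak compactness and Fatou's lemma then give the matching lower bound for the minima.

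\emph{Tubes.} Fix $h$, and put $B_i=D_i\times[2y_0,2y_0+h]\subset M'$. Since $M'$ is connected and $n\geq3$, we can join each pair $B_i,B_j$ by a solid tube $C_{ij}$. We take the tubes mutually disjoint and meeting $\Omega\cup\bigcup B_i$ only along their end faces, so that the whole union is a Lipschitz domain.

Let $k_{ij}$ be the least $g'$-energy of a function on $C_{ij}$ with end values $0$ and $1$. Consider the energy $\int\kappa|\nabla u|^2_{g'}dV_{g'}$, where $\kappa$ equals $1$ on $\{y\leq2y_0\}$, $1/\eta$ on the $B_i$, $c_{ij}/k_{ij}$ on $C_{ij}$, and $\eta$ elsewhere.

As $\eta\to0$, its minimum tends to that of \eqref{net}. For the upper bound, extend a competitor for \eqref{net} by constants on the $B_i$, by the minimizers on the tubes, and then to a fixed $H^1$ function. For the lower bound, discard the region where $\kappa=\eta$, and note that weak limits of minimizers are constant on each $B_i$.

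\emph{Smoothing.} Fix $\eta$. Replace the characteristic functions of the pieces by smooth partitions of unity that converge to them almost everywhere, keeping $\kappa=1$ on $\{y\leq2y_0\}$. The coefficients stay between fixed positive bounds, so the minima converge. Put $g'_S=\kappa^{2/(n-2)}g'$. This metric depends continuously on $S$, and the $B_i$ have large volume when $\eta$ is small.

A diagonal choice now gives families with $\langle(T'_S-T_S)f,f\rangle\to0$, uniformly in $S$, for a dense set of $f$. It remains to see that the operators $T'_S-T$ lie in a fixed norm-compact set.

Let $u'$ be the $g'_S$-harmonic extension of some $f\geq0$ from $\Sigma$, and let $A=\max_{\Sigma'}u'$. The maximum principle in $\Omega$ gives $u'\leq C\|f\|+c_0A$ on $\{y=3y_0/2\}$, where $C$ and $c_0<1$ depend only on $\Omega$. The maximum principle beyond this hypersurface then gives $A\leq C\|f\|/(1-c_0)$.

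So for any $f$, the extensions defining $T'_Sf$ and $Tf$ differ by a harmonic function on $\Omega$ that vanishes on $\Sigma$ and is $O(\|f\|)$. Hence the symmetric operators $T'_S-T$ are uniformly bounded from $L^2$ to $H^1$. This gives the required compactness.
\end{proof}

Fix nonnegative, nonzero functions $\chi\in C_c^\infty((1,2))$ and $\vartheta\in C_c^\infty([0,1))$. For an integer $p\geq1$, large $K$ and $z\in\partial M$, put
\[
\psi_{K,z}=K^{2-2p}\Delta^{p-1}\big[\vartheta(K^2d(x,z)^2)\,\chi(Ky)\big].
\]
These functions are bounded uniformly in $K$ and $z$. Let $Z_K\subset\partial M$ be a maximal $K^{-2}$-separated set, so that $|Z_K|\leq CK^{2n-2}$.

The next lemma says that the $\psi_{K,z}$ split every large group of eigenvalues near $K$. It is essential that $m$ does not depend on $p$.

\begin{lemma}[Splitting]\label{split}
There is an integer $m=m(n)$ such that the following holds for each $p$ and all sufficiently large $K$. Let $\|\psi\|_{C^3}\leq1/2$, and let $E$ be spanned by $m+1$ orthonormal eigenfunctions of $\L_\psi$ whose eigenvalues are within $3\sqrt K$ of $K$. Then there are $z\in Z_K$ and unit vectors $f,f'\in E$ with
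\[
\int\psi_{K,z}\big(|\nabla\P_\psi f|^2-|\nabla\P_\psi f'|^2\big)\,dV\geq K^{-n}.
\]
\end{lemma}

\begin{proof}
Suppose this fails along a sequence $K\to\infty$. Let $u_0,\dots,u_m$ be the harmonic extensions of the eigenfunctions. The subharmonic function $\sum u_i^2$ attains its maximum $A^2\geq1/|\partial M|$ at a boundary point. Dilate by $K$ about this point, and divide the $u_i$ by $A$.

By Schauder estimates, a subsequence converges locally in $C^2$ to harmonic functions $U_i$ on $\R^{n-1}\times[0,\infty)$. They have bounded gradients, and $(\partial_y+1)U_i=0$ at $y=0$. Moreover $\sum U_i^2\leq1$, with equality at the origin. The bounded harmonic function $(\partial_y+1)U_i$ must vanish, so $U_i=e^{-y}f_i(x)$.

For a unit vector $e\in\R^{m+1}$ put $f_e=\sum e_if_i$. The interior gradient estimate gives $|\nabla f_e|\leq C(n)$. Let $F=f_e^2-f_{e'}^2$ for two unit vectors $e,e'$.

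After dilation, the integrals in the statement are $O(K^{-2})$ and $Z_K$ becomes dense. We pass to the limit, use $2|\nabla U|^2=\Delta(U^2)$, and integrate by parts. This gives
\[
\vartheta(|\cdot|^2)*(\Delta_x+4)^pF=0\qquad\text{on }\R^{n-1}.
\]
The Fourier transform of $\vartheta(|\cdot|^2)$ is positive on $\{|\xi|<3/2\}$, so $\hat F$ vanishes there.

Fix a Schwartz function $\Phi\geq0$ with $\int\Phi=1$ and $\Phi(0)>0$, whose Fourier transform is supported in the unit ball. Then $\int\Phi F=0$, so $\int\Phi f_e^2$ does not depend on $e$. Summing over a basis shows that it is at most $1/(m+1)$. For $e=(f_i(0))_i$ we have $f_e(0)=1$, so it is at least some $c(n)>0$. This is a contradiction if $m\geq1/c(n)$.
\end{proof}

Finally we choose the moments that will be prescribed. Put $r_0=2m\ell+2n$. For $v\in\mathcal V$ and a unit covector $\xi$ at $x\in\partial M$, let $\zeta=\sqrt{-1}\,\xi^\sharp-\partial_y$ and define
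\[
d_r(v)=\nabla^rG_v(x,0)(\zeta,\dots,\zeta),\qquad d(v)=(d_r(v))_{1\leq r\leq r_0}\in\mathbb C^{r_0}.
\]

\begin{lemma}\label{design}
There are functions $v^\pm_{\alpha i}\in\mathcal V$, for $1\leq\alpha\leq\ell$ and $1\leq i\leq m$, such that:
\begin{enumerate}
\item For each $\alpha$, the quadratic form of $\sum_i(v^+_{\alpha i}\otimes v^+_{\alpha i}-v^-_{\alpha i}\otimes v^-_{\alpha i})$ vanishes on every eigenspace of $\L$.
\item The $2m\ell$ vectors $d(v^\pm_{\alpha i})$ are linearly independent over $\mathbb C$ at every point of $S^*\partial M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $G_v$ is harmonic, $d_r(v)$ is a linear function of the $(r-1)$-jet of $v$ at $x$. Suppose that in normal coordinates $x'$ the Taylor series of $v$ begins with $(\xi\cdot x')^{r-1}$. Then that of $G_v$ begins with $\frac1r\operatorname{Im}(\xi\cdot x'+\sqrt{-1}\,y)^r$, and so $d_r(v)\neq0$. Hence $d_1,\dots,d_{r_0}$ are independent over $\mathbb C$ as functions on jets.

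A distribution supported at a point that annihilates all but finitely many $\phi_j$ is smooth, hence zero. So the eigenfunctions outside any finite set realize all jets of a given order at a given point. By compactness we can choose $\mathcal V_1,\mathcal V_2\subset\mathcal V$, each a finite sum of eigenspaces, with no eigenvalue in common, and each realizing all $r_0$-jets at every point.

We choose $m\ell$ functions $v'_{\alpha i}\in\mathcal V_1$ and $m\ell$ functions $v''_{\alpha i}\in\mathcal V_2$ one at a time, keeping their vectors $d$ independent everywhere. At a given point of $S^*\partial M$, the bad choices for the next function form a subspace of real codimension at least $r_0-2m\ell=2n$. Since $\dim S^*\partial M=2n-3$, the union of these subspaces has measure zero, and a good choice exists.

Put $v^\pm_{\alpha i}=v'_{\alpha i}\pm v''_{\alpha i}$. Then (2) holds. The form in (1) is $4\sum_i\langle f,v'_{\alpha i}\rangle\langle f,v''_{\alpha i}\rangle$, which vanishes on every eigenspace.
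\end{proof}

We abbreviate these functions as $v_\iota$, where $\iota=(\alpha,i,\pm)$, and write $\rho_\iota=\rho_{v_\iota}$.

\section{Main Results}

We shall prove the following precise form of the Main Theorem.

\begin{thm}\label{precise}
Let $g$ be an admissible metric on $M$, and let $(M_\alpha,g'_\alpha)$, $1\leq\alpha\leq\ell$, agree with $(M,g)$ on a collar. Then there are a smooth function $\psi$ and smooth metrics $g_\alpha$ on $M_\alpha$ such that
\[
\sigma_j(M_\alpha,g_\alpha)=\sigma_j(M,g_\psi)\qquad\text{for all $j$ and $\alpha$}.
\]
The function $\psi$ is arbitrarily small in $C^\infty$, is supported in an arbitrarily thin collar, and vanishes to infinite order on $\partial M$. Each $g_\alpha$ is conformal to $g'_\alpha$ and equals $g_\psi$ on a collar. The volumes of the $g_\alpha$ can be taken distinct and arbitrarily large.
\end{thm}

We take $y_0$ so small that all the metrics agree on $\{y\leq3y_0\}$. In the proof we choose, in this order, a weight $\mu$, a large integer $a_0$, and small numbers $\delta$, $\epsilon$, $t$. Constants $C$ are independent of $a_0,\delta,\epsilon,t$ unless we say otherwise.

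\subsection{Conformal factors near the boundary}

For $a\geq1$, let $\Pi_a$ be the spectral projection of $\L$ for the interval $[(a-1)^2,a^2)$. We call this interval the $a$-th \emph{block}, and write $b(j)$ for the block containing $\sigma_j$.

Put $L_b=\{b^{-2}\leq y\leq8b^{-2}\}$, and fix a large $b_0$ with $L_{b_0}\subset\C$. By (F2), for $b\geq b_0$, $r\geq1$ and all $N\geq0$,
\begin{equation}\label{decay}
\|\P\Pi_af\|_{H^r(L_b)}\leq C_{r,N}\,b^{2r-1}\min(1,b/a)^N\|f\|.
\end{equation}

Let $H=\sum_{b\geq b_0}\Pi_b$. For boundary functions $F=(F_1,\dots,F_{r_0})$ define
\[
\psi[F]=\sum_{r=1}^{r_0}\Delta^{r-1}V_r,\qquad V_r(\cdot,y)=\chi(y\L)\L^{1-r}HF_r.
\]
The function $\psi[\Pi_bF]$ is supported in $L_b$. By the Sobolev inequality,
\begin{equation}\label{size}
\|\psi[\Pi_bF]\|_{C^s}\leq C_sb^{q_0+2s}\|\Pi_bF\|,\qquad q_0=2(r_0+n).
\end{equation}
We now fix
\[
q=q_0+12n+8,\qquad\text{and an integer $p$ with }2p\geq q+4n+4.
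\]
This $p$ is used in the functions $\psi_{K,z}$. Put $\kappa_{ab}=1$ if $|a-b|\leq1$, and $\kappa_{ab}=|a^2-b^2|^{-3/4}$ otherwise.

\begin{lemma}\label{pdo}
For $w\in C^\infty(\C)$ we have $B_{\psi[F]}w=\sum_rA_{r,w}F_r$ with $A_{r,w}\in\Psi^0$. If $w=G_v$, the principal symbol of $A_{r,w}$ is $c_r\overline{d_r(v)}$ for a constant $c_r>0$.

Moreover, there is an integer $k$ such that, for $\|w\|_{C^k(\C)}\leq1$ and all $N\geq0$,
\begin{align}
\|\Pi_aA_{r,w}\Pi_b\|&\leq C_N\,\kappa_{ab}\min(1,b/a)^N,\label{block}\\
\sum_{z\in Z_{b^2}}\|\Pi_aB_{\psi_{b^2,z}}w\|&\leq C_N\,b^{-q-4}\min(1,b/a)^N\qquad(b\geq b_0).\label{quiet}
\end{align}
Every fixed operator in $\Psi^0$ also satisfies \eqref{block}.
\end{lemma}

\begin{proof}
Write $dV=\varrho_y\,dy\,dA$, where $\varrho_y=1+O(y)$. By Lemma \ref{var}(2),
\[
A_{r,w}^*=H\int_0^{y_0/2}\L^{1-r}\chi(y\L)\,\varrho_y\,(D_{r,w}\P)(y)\,dy.
\]
By (F1) and (F2), the integrand is bounded in $\Psi^1$, and $y^2$ times the integrand is bounded in $\Psi^{-1}$. So its symbol is $O(\langle\xi\rangle(1+y\langle\xi\rangle)^{-2})$, with the corresponding bounds on derivatives. The integral therefore lies in $\Psi^0$, and it depends continuously on $w\in C^\infty(\C)$.

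Replace each factor by its leading symbol, and each coefficient by its value at $y=0$. This changes the integral by an element of $\Psi^{-1}$. For $w=G_v$ what remains is
\[
2^{r-1}d_r(v)\int_0^\infty|\xi|\chi(y|\xi|)e^{-y|\xi|}\,dy=c_rd_r(v).
\]

By continuity in $w$, there is $k\geq2\max(p,r_0)$ with $\|[\L,A_{r,w}]\|\leq C\|w\|_{C^k}$. Hence $\|\Pi_aA_{r,w}\Pi_b\|\leq C|a^2-b^2|^{-1}$ when $|a-b|\geq2$. On the other hand, if $F_r=\Pi_bF_r$ then $\|V_r\|_{L^2(M)}\leq Cb^{1-2r}\|F_r\|$. So \eqref{decay} gives $\|\Pi_aA_{r,w}\Pi_b\|\leq C_N\min(1,b/a)^N$. A weighted geometric mean of these two bounds is \eqref{block}. For a fixed operator in $\Psi^0$, the second bound follows from its boundedness on all Sobolev spaces.

By Lemma \ref{var}(2) and \eqref{decay}, each term in \eqref{quiet} is at most
\[
C_Nb^{4-4p}\,b^{2p-1}\min(1,b/a)^N.
\]
There are $O(b^{4n-4})$ terms, and \eqref{quiet} follows from the choice of $p$.
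\end{proof}

By Lemma \ref{design}(2), the matrix of operators $(A_{r,G_{v_\iota}})_{\iota,r}$ has surjective principal symbol. It therefore has a right parametrix, which we may take to be real. Thus there is a matrix $W$ of operators in $\Psi^0$ such that, for every $\theta=(\theta_\iota)$,
\begin{equation}\label{param}
-B_{\psi[W\theta]}G_{v_\iota}=\theta_\iota+(\mathcal E\theta)_\iota,\qquad\mathcal E\in\Psi^{-1}.
\end{equation}

We now choose the weight. Let $C_N$ be an increasing sequence that dominates the following constants:
\begin{itemize}
\item those in \eqref{decay} for $r=1$;
\item those in \eqref{block}, also for the entries of $W$ and of $(1+\L)\mathcal E$;
\item those in \eqref{quiet}, with $N+4$ in place of $N$;
\item the numbers $\sup a^{N+1}\|\Pi_aQ^*\delta_Y\|$, where the supremum is over $a\geq1$ and the Dirac masses $\delta_Y$ on $\Sigma$.
\end{itemize}
Choose nondecreasing integers $0\leq N(a)\leq a$, tending to infinity so slowly that $C_{N(a)}\leq C_0a^{1/4}$. Define $\mu_1=1$ and $\mu_a=\mu_{a-1}(a/(a-1))^{N(a)}$. Then $\mu_a\leq\mu_{a+1}\leq4\mu_a$, and $\mu_a/a^s$ is eventually increasing for every $s$. Also
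\begin{equation}\label{weight}
C_{N(a)}(b/a)^{N(a)}\leq C_0a^{1/4}\mu_b/\mu_a\qquad\text{for }b\leq a.
\end{equation}

Let $X$ be the space of boundary functions for which
\[
\|f\|_X=\sup_a\mu_a\|\Pi_af\|
\]
is finite. It embeds continuously in $C^\infty(\partial M)$. The set
\[
\K=\{\theta=(\theta_\iota):\|\theta_\iota\|_X\leq\delta\text{ for all }\iota\}
\]
is convex, and it is compact in the $L^2$ topology.

From now on we consider only the conformal factors
\begin{equation}\label{class}
\psi=\psi_\omega+\psi[W\theta],\qquad
\psi_\omega=\sum_{b\geq b_0}\frac{\delta b^q}{\mu_b}\sum_{z\in Z_{b^2}}\omega_{b,z}\,\psi_{b^2,z},
\end{equation}
where $\theta\in\K$ and $|\omega_{b,z}|\leq2$. The parameter $\omega$ will separate the eigenvalues, and $\theta$ will prescribe the moments.

\begin{lemma}\label{structure}
The function $\psi$ is smooth, vanishes to infinite order on $\partial M$, depends continuously on $\theta$, and satisfies $\|\psi\|_{C^s}\leq C_s\delta$ for all $s$. Put $\D=\L_\psi-\L$. For small $\delta$ the following hold.
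\begin{enumerate}
\item $\|\D f\|_X\leq C\delta\|f\|_{C^{k+1}}\leq C\delta\|f\|_X$.
\item $\|Q_\psi^*\rho-Q^*\rho\|_X\leq C\delta\,|\rho|(\Sigma)$. In particular $\|Q_\psi^*\delta_Y\|_X\leq C$ for $Y\in\Sigma$.
\item $Q_\psi^*\rho_\iota=v_\iota+\theta_\iota+e_\iota$, where $\mu_a\|\Pi_ae_\iota\|\leq C\delta(a^{-1}+\delta)$ for all $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sum_b\kappa_{ab}\leq C$ and $\sum_{b\leq a-2}\kappa_{ab}\leq Ca^{-1/2}$. Use \eqref{block} with $N=N(a)$ for $b\leq a-2$, and with $N=0$ for the other $b$. By \eqref{weight}, the operators $A_{r,w}$ with $\|w\|_{C^k}\leq1$, and the entries of $W$ and $(1+\L)\mathcal E$, are uniformly bounded on $X$. The first assertions now follow from \eqref{size} and the rapid growth of $\mu$.

Similarly, for $\|w\|_{C^k}\leq1$, \eqref{quiet} and \eqref{weight} give
\begin{equation}\label{quiet2}
\mu_a\|\Pi_aB_{\psi_\omega}w\|\leq C\delta\Big(\sum_{b\leq a}a^{-15/4}+\sum_{b>a}b^{-4}\Big)\leq C\delta a^{-1}.
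\end{equation}
Altogether, $\|B_\psi w\|_X\leq C\delta\|w\|_{C^k(\C)}$.

Since $\|\psi\|_{C^{k+2}}\leq C\delta$, elliptic estimates give
\[
\|\P_\psi f\|_{C^k}\leq C\|f\|_{C^{k+1}},\qquad
\|(\G_\psi-\G)\rho\|_{C^k(\C)}\leq C\delta\,|\rho|(\Sigma),
\]
as well as $\|\G\rho\|_{C^k(\C)}\leq C|\rho|(\Sigma)$. Now (1) and (2) follow from Lemma \ref{var}(1). The bound $\|Q^*\delta_Y\|_X\leq C$ comes from \eqref{weight} with $b=1$.

For (3), combine Lemma \ref{var}(1), \eqref{rho} and \eqref{param} to get
\[
e_\iota=(\mathcal E\theta)_\iota-B_{\psi_\omega}G_{v_\iota}-B_\psi(\G_\psi-\G)\rho_\iota.
\]
The three terms contribute at most $C\delta a^{-2}$, $C\delta a^{-1}$ and $C\delta^2$ to $\mu_a\|\Pi_ae_\iota\|$.
\end{proof}

Let $\Pi^\psi_a$ be the spectral projection of $\L_\psi$ for the $a$-th block. The next lemma allows us to use these projections in place of $\Pi_a$.

\begin{lemma}\label{compare}
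For small $\delta$,
\begin{align}
\mu_a\|\Pi_a^\psi f\|&\leq C\max_{|b-a|\leq1}\mu_b\|\Pi_bf\|+C\delta a^{-1}\|f\|_X,\label{cmp1}\\
\|f\|_X&\leq C\sup_a\mu_a\|\Pi_a^\psi f\|.\label{cmp2}
\end{align}
\end{lemma}

\begin{proof}
Put $f_-=\sum_{b\leq a-2}\Pi_bf$ and $f_+=\sum_{b\geq a+2}\Pi_bf$. The blocks occurring in $f_\pm$ are at distance at least $a$ from the $a$-th block. Differentiating in $s$, we obtain
\[
\Pi_a^\psi f_\pm=\mp\int_0^\infty e^{\pm s\L_\psi}\,\Pi_a^\psi\,\D\,e^{\mp s\L}f_\pm\,ds.
\]
Let $\beta_a=\mu_a\|\Pi_a^\psi\|_{X\to L^2}$, which is finite. By Lemma \ref{structure}(1),
\[
\mu_a\|\Pi_a^\psi f_\pm\|\leq C\beta_a\delta a^{-1}\|f\|_X.
\]
So $\beta_a\leq C+C\delta\beta_a$. Hence $\beta_a\leq C$, and \eqref{cmp1} follows.

An eigenfunction $\phi$ of $\L_\psi$ lies in $X$, because $(\L-\sigma)\phi=-\D\phi\in X$. Let $\beta<\infty$ be the best constant in \eqref{cmp2} on the span of finitely many such eigenfunctions. Apply the same identity with $\L$ and $\L_\psi$ interchanged. It gives $\beta\leq C+C\delta\beta$, so $\beta\leq C$. Now pass to the limit.
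\end{proof}

\begin{lemma}\label{move}
For small $\delta$ and $b=b(j)$,
\[
|\sigma_j(\psi)-\sigma_j|\leq C\delta,\qquad
|\sigma_j(\psi)-\sigma_j(\psi_\omega)|\leq C\delta\,b^{q_0+7}/\mu_b.
\]
\end{lemma}

\begin{proof}
Let $\phi$ be a unit eigenfunction of $\L_\psi$ with eigenvalue in the $a$-th block. By \eqref{cmp1} and duality, $\|\Pi_c\phi\|\leq C\min(1,\mu_c/\mu_a)$ for all $c$.

For $b_0\leq b\leq a$, the bounds \eqref{decay} and \eqref{weight} give
\[
\|\nabla\P\phi\|_{L^2(L_b)}\leq Cb\sum_{c\leq b}\frac{\mu_c}{\mu_a}+Cb\sum_{c>b}c^{1/4}\frac{\mu_b}{\mu_c}\min\Big(1,\frac{\mu_c}{\mu_a}\Big)\leq Ca^3\frac{\mu_b}{\mu_a}.
\]
For $b>a$ we use instead $\|\nabla\P\phi\|_{L^2(M)}\leq Ca$. Put $\Upsilon_s=\sum_{b\geq b_0}b^s\mu_b^{-1}1_{L_b}$ for $s\geq0$. It follows that
\[
\int\Upsilon_s|\nabla\P\phi|^2\leq C_sa^{s+7}/\mu_a.
\]

The same bound holds with $\P_\psi$ in place of $\P$. Indeed, $\Upsilon_s$ is bounded, and the energy estimate gives $\|\nabla(\P_\psi\phi-\P\phi)\|_{L^2}\leq2\|\psi\nabla\P\phi\|_{L^2}$. Moreover $|\psi|\leq C\delta\Upsilon_{q+4n}$, so $\psi^2\leq C\delta^2\Upsilon_0$ by the Cauchy--Schwarz inequality.

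The class \eqref{class} is convex and contains $0$. Along a segment in it, $\sigma_j$ is Lipschitz. Its derivative is almost everywhere $\int\dot\psi|\nabla\P_\psi\phi|^2$ for some unit eigenfunction $\phi$. On the segment from $0$ to $\psi$ we have $|\dot\psi|\leq C\delta\Upsilon_{q+4n}$, and this gives the first assertion. In particular $|a-b(j)|\leq1$. On the segment from $\psi_\omega$ to $\psi$ we have $|\dot\psi|\leq C\delta\Upsilon_{q_0}$ by \eqref{size}, and this gives the second.
\end{proof}

\subsection{Separation of the eigenvalues}

Put $\gamma_b=\delta\,b^{q_0+8}/\mu_b$. By Lemma \ref{move}, the parameter $\theta$ moves the eigenvalues in the $b$-th block by at most $C\gamma_b/b$.

\begin{prop}\label{gaps}
There is $b_1$ such that, for every small $\delta$, some $\omega$ satisfies
\[
\sigma_{j+m}(\psi_\omega)-\sigma_j(\psi_\omega)\geq\gamma_{b(j)}\qquad\text{whenever }b(j)\geq b_1.
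\]
\end{prop}

\begin{proof}
Take the $\omega_{b,z}$ independent and uniformly distributed in $[-1,1]$. Fix $j$, and put $b=b(j)$, $K=b^2$ and $\epsilon_b=\delta b^q/\mu_b$. Then $\gamma_b=\epsilon_bK^{-6n}$.

For $z\in Z_K$, freeze all the other coordinates of $\omega$, and regard
\[
\Theta_z(s)=\sigma_0(\psi_\omega)+\dots+\sigma_j(\psi_\omega)
\]
as a function of $s=\omega_{b,z}\in[-2,2]$. By Ky Fan's principle, it is the least total energy of $j+1$ functions with orthonormal boundary values. The energy is affine in $s$, so $\Theta_z$ is concave. Its Lipschitz constant is at most $C\epsilon_b\max\Theta_z\leq C\epsilon_bK^n$.

Put $h=4K^{-5n}$ and $\Xi_z(s)=2\Theta_z(s)-\Theta_z(s+h)-\Theta_z(s-h)$. Then $\Xi_z\geq0$, and
\[
\int_{-1}^1\Xi_z\,ds\leq C\epsilon_bK^nh^2\leq C\gamma_bK^{-3n}.
\]
Hence the event $\Xi_z\geq2\gamma_b$ has probability at most $CK^{-3n}$.

Suppose that $\sigma_{j+m}(\psi_\omega)-\sigma_j(\psi_\omega)<\gamma_b$. Apply Lemma \ref{split} to the eigenfunctions with indices $j,\dots,j+m$, to obtain $z$, $f$ and $f'$. As test functions we use harmonic extensions for the metric at $s$. At $s+h$ we take those of the first $j$ eigenfunctions and of $f'$. At $s-h$ we take those of the first $j$ eigenfunctions and of $f$. Adding the two bounds gives
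\[
\Theta_z(s+h)+\Theta_z(s-h)\leq2\Theta_z(s)+2\gamma_b-h\epsilon_bK^{-n}=2\Theta_z(s)-2\gamma_b.
\]
So $\Xi_z\geq2\gamma_b$ for some $z\in Z_K$.

There are $O(K^{2n-2})$ points $z$ and $O(K^{n-1})$ indices $j$ with $b(j)=b$. Thus the required inequality fails in the $b$-th block with probability $O(b^{-6})$. For large $b_1$, the sum of these probabilities over $b\geq b_1$ is less than $1$.
\end{proof}

Fix such an $\omega$, so that $\psi$ depends only on $\theta$. Let $a_0\geq b_1$ be large, and in particular so large that all $v_\iota$ lie in blocks below $a_0/2$. We divide the indices $j$ into \emph{clusters}.

The indices with $b(j)<a_0$ are \emph{low}. They are grouped according to the eigenspaces of $\L$. The other indices are \emph{high}. We join two consecutive high indices when
\[
\sigma_{j+1}(\psi_\omega)-\sigma_j(\psi_\omega)<c\gamma_{b(j)},
\]
and the high clusters are the maximal chains. The ratios $\gamma_{b+1}/\gamma_b$ are bounded above and below. So for a small fixed $c>0$, Proposition \ref{gaps} shows that a high cluster has at most $m$ elements.

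We denote a cluster by $E$, and use the same letter for the corresponding spectral subspace of $\L_\psi$. Let $P_E$ be the orthogonal projection onto it. For a high cluster, let $a(E)$ be the block $b(j)$ of its first index, and put $\gamma_E=\gamma_{a(E)}$. For a low cluster put $\gamma_E=1$.

By Lemma \ref{move}, if $a_0$ is large and $\delta$ is small, the clusters stay separated for all $\theta\in\K$. More precisely, the eigenvalues of each cluster, and no others, lie inside a circle independent of $\theta$. Its radius and its distance from the spectrum of $\L_\psi$ are comparable to $\gamma_E$, with constants that may depend on $a_0$.

In particular $P_E$ is continuous in $\theta$. Since $\K$ is compact and convex, each $E$ has an orthonormal basis that is continuous in $\theta$. For a low cluster we take the basis obtained by orthonormalizing the $P_E\phi_j$. Its elements are $\phi_j+O(\delta)$, with a constant depending on $a_0$.

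For $a\geq a_0$ put $|f|_a^2=\sum_{a(E)=a}\|P_Ef\|^2$. We record three estimates:
\begin{align}
\mu_a|Q_\psi^*\rho_\iota-\theta_\iota|_a&\leq C\delta(a_0^{-1}+\delta),\label{e1}\\
\sum_{a(E)=a}\|Q_\psi P_E\|_{HS}^2&\leq C\mu_a^{-2},\label{e2}\\
\mu_a|Q_\psi^*\rho_{\phi_j}|_a&\leq C(a_0)\,\delta\qquad\text{for low }j\geq1.\label{e3}
\end{align}
The first follows from \eqref{cmp1} and Lemma \ref{structure}(3). For the second, the Hilbert--Schmidt sum equals $\int_\Sigma|Q_\psi^*\delta_Y|_a^2\,dY$, and we use \eqref{cmp1} and Lemma \ref{structure}(2). For the third, both $Q_\psi^*\rho_{\phi_j}-\phi_j$ and $(\L_\psi-\sigma_j)\phi_j=\D\phi_j$ have $X$-norm at most $C(a_0)\delta$. Moreover, $\L_\psi-\sigma_j$ is bounded below on the high clusters by a positive constant depending on $a_0$.

\subsection{Matching the spectra}

The low eigenvalues will be matched by adjusting the interiors. For each $\alpha$ and each low cluster $E\neq\{0\}$, let $\tau_{\alpha,E}$ be a symmetric matrix indexed by $E$. Let $\mathcal T$ be the set of all such families $\tau$ with norm at most $\sqrt\delta$. On $L^2(\Sigma)$ define
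\[
S_{\alpha,\tau}=\sum_{i=1}^m(\rho^+_{\alpha i}\otimes\rho^+_{\alpha i}-\rho^-_{\alpha i}\otimes\rho^-_{\alpha i})
+\sum_{\substack{E\text{ low}\\E\neq\{0\}}}\ \sum_{j,j'\in E}(\tau_{\alpha,E})_{jj'}\,\rho_{\phi_j}\otimes\rho_{\phi_{j'}}.
\]
These operators annihilate constants, by \eqref{rho}.

Apply Proposition \ref{fill} to $(M_\alpha,g'_\alpha)$ and this family, with a small $t\leq\epsilon$. Multiply the resulting metrics by $(1+\psi)^{2/(n-2)}$. We obtain metrics $g_\alpha(\theta,\tau)$, and we call their Dirichlet-to-Neumann operators $\L^\alpha$. Minimize the energy first over the region inside $\Sigma$, and apply Lemma \ref{var}(3). This gives
\begin{equation}\label{diff}
\L^\alpha=\L_\psi+Q_\psi^*\hat SQ_\psi,\qquad\|\hat S-tS_{\alpha,\tau}\|\leq C_*\epsilon t.
\end{equation}
Here and below, $C_*$ may depend on $a_0$ and $\delta$, but not on $\theta$, $\tau$, $\epsilon$, $t$ or the cluster.

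\begin{lemma}\label{effective}
For small $\epsilon$ there are symmetric operators $A_{\alpha,E}$ on $E$, continuous in $(\theta,\tau)$, whose eigenvalues are those of $\L^\alpha$ with indices in $E$. They satisfy
\[
\big\|t^{-1}(A_{\alpha,E}-\L_\psi|_E)-P_EQ_\psi^*S_{\alpha,\tau}Q_\psi P_E\big\|\leq C_*\epsilon\|Q_\psi P_E\|^2.
\]
\end{lemma}

\begin{proof}
Write $P=P_E$, $R_z=(\L_\psi-z)^{-1}$ and $\nu=\|Q_\psi P\|^2$. By \eqref{e2}, $\nu\leq C_*\gamma_E$.

For $z$ on the circle around $E$, the operator $F_z=Q_\psi R_zQ_\psi^*$ has norm at most $C_*$. Indeed, the eigenvalues at distance more than $1$ from $z$ contribute at most $\|Q_\psi\|_{HS}^2\leq C$. For a high cluster the others contribute at most $C_*\mu_{a(E)}^{-2}/\gamma_E\leq C_*$, by \eqref{e2}. For a low cluster the circle stays a fixed distance from the spectrum.

So for small $t$ we have, on all the circles,
\[
(\L^\alpha-z)^{-1}=R_z-R_zQ_\psi^*\,\hat S(1+F_z\hat S)^{-1}\,Q_\psi R_z.
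\]
The same holds with $\hat S$ replaced by $s\hat S$, $0\leq s\leq1$, so no eigenvalue crosses a circle during this deformation. Hence the circle around $E$ encloses exactly the eigenvalues of $\L^\alpha$ with indices in $E$. Let $P'$ be their spectral projection, and let $\lambda$ be the center of the circle.

Compress the resolvent formula to $E$, and integrate it against $1$ and against $z-\lambda$. Write $\hat S(1+F_z\hat S)^{-1}=\hat S+O(t^2)$. The integrals containing $\hat S$ are evaluated by moving the contour to infinity. The result is
\begin{align*}
PP'P&=P+O(t^2\nu/\gamma_E),\\
P(\L^\alpha-\lambda)P'P&=(\L_\psi-\lambda)P+PQ_\psi^*\hat SQ_\psi P+O(t^2\nu),
\end{align*}
with constants $C_*$. In particular $\Gamma=PP'P$ is invertible on $E$, and $P'\Gamma^{-1/2}$ maps $E$ isometrically onto the range of $P'$. Put
\[
A_{\alpha,E}=\Gamma^{-1/2}P\L^\alpha P'P\,\Gamma^{-1/2}.
\]
The right side of the second formula is $O(\gamma_E)$. Therefore
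\[
A_{\alpha,E}=\L_\psi|_E+PQ_\psi^*\hat SQ_\psi P+O(t^2\nu),
\]
and the lemma follows from \eqref{diff}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
All the manifolds have $\sigma_0=0$. So by Lemma \ref{effective}, it suffices to find $(\theta,\tau)\in\K\times\mathcal T$ with $A_{\alpha,E}=\L_\psi|_E$ for all $\alpha$ and all $E\neq\{0\}$. We define a map $(\theta,\tau)\mapsto(\theta',\tau')$ whose fixed points have this property.

\emph{Low clusters.} Let $Y_{\alpha,E}$ be the matrix of $t^{-1}(A_{\alpha,E}-\L_\psi|_E)$ in the chosen basis of $E$, and put
\[
\tau'_{\alpha,E}=\tau_{\alpha,E}-Y_{\alpha,E}.
\]
This basis is within $C(a_0)\delta$ of the $\phi_j$. Also $\|Q_\psi^*\rho_v-v\|\leq C(a_0)\delta$ for the finitely many $v$ that occur in $S_{\alpha,\tau}$. By Lemma \ref{design}(1), the first sum in $S_{\alpha,\tau}$ contributes at most $C(a_0)\delta$ to $Y_{\alpha,E}$. The second contributes $\tau_{\alpha,E}$, up to an error of the same size. Hence
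\begin{equation}\label{tau}
|\tau'|\leq C(a_0)\delta+C_*\epsilon.
\end{equation}

\emph{High clusters.} Put $w^\pm_{\alpha i}=P_EQ_\psi^*\rho^\pm_{\alpha i}$, and define a symmetric operator on $E$ by
\begin{equation}\label{rest}
Y_{\alpha,E}=t^{-1}(A_{\alpha,E}-\L_\psi|_E)-\sum_{i=1}^m(w^+_{\alpha i}\otimes w^+_{\alpha i}-w^-_{\alpha i}\otimes w^-_{\alpha i}).
\end{equation}
By Lemma \ref{effective}, \eqref{e2}, \eqref{e3} and $|\tau|\leq\sqrt\delta$,
\begin{equation}\label{restbound}
\sum_{a(E)=a}\|Y_{\alpha,E}\|\leq\big(C(a_0)\delta^{5/2}+C_*\epsilon\big)\mu_a^{-2}.
\end{equation}

Let $Y_+$ and $Y_-$ be the positive and negative parts of $Y_{\alpha,E}$, so that $Y_{\alpha,E}=Y_+-Y_-$. Let $e_1,e_2,\dots$ be the chosen basis of $E$, and put $e_i=0$ for $\dim E<i\leq m$. Define
\[
f^+_{\alpha i,E}=Y_-^{1/2}e_i,\qquad f^-_{\alpha i,E}=Y_+^{1/2}e_i.
\]
These vectors are continuous in $(\theta,\tau)$ and have norm at most $\|Y_{\alpha,E}\|^{1/2}$. Because $\dim E\leq m$, they satisfy
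\begin{equation}\label{roots}
\sum_{i=1}^m(f^+_{\alpha i,E}\otimes f^+_{\alpha i,E}-f^-_{\alpha i,E}\otimes f^-_{\alpha i,E})=-Y_{\alpha,E}.
\end{equation}
For $\iota=(\alpha,i,\pm)$, put
\[
\theta'_\iota=\sum_{E\text{ high}}\Big(f_{\iota,E}-P_E(Q_\psi^*\rho_\iota-\theta_\iota)\Big).
\]
By \eqref{cmp2}, \eqref{e1} and \eqref{restbound},
\begin{equation}\label{theta}
\|\theta'_\iota\|_X\leq C\delta(a_0^{-1}+\delta)+C\big(C(a_0)\delta^{5/2}+C_*\epsilon\big)^{1/2}.
\end{equation}

\emph{The fixed point.} Choose $a_0$ large, then $\delta$ small, and then $\epsilon$ small. The right side of \eqref{theta} is then at most $\delta$, and that of \eqref{tau} is at most $\sqrt\delta$. So our map sends the compact convex set $\K\times\mathcal T$ into itself. It is continuous, since each term of the series for $\theta'_\iota$ is continuous and the series converges uniformly in $L^2$. By Schauder's theorem it has a fixed point.

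At the fixed point, $Y_{\alpha,E}=0$ for every low cluster $E\neq\{0\}$. For a high cluster, apply $P_E$ to the equation $\theta'_\iota=\theta_\iota$. This gives $w^\pm_{\alpha i}=f^\pm_{\alpha i,E}$. Then \eqref{rest} and \eqref{roots} give $A_{\alpha,E}=\L_\psi|_E$. Thus every $g_\alpha=g_\alpha(\theta,\tau)$ has the same Steklov spectrum as $g_\psi$.

The weight $\mu$ was chosen before $\delta$, so Lemma \ref{structure} shows that $\psi\to0$ in $C^\infty$ as $\delta\to0$. The support of $\psi$ lies in $\C$, which is as thin as we wish. Finally, we can apply Proposition \ref{fill} to $M_1,\dots,M_\ell$ in turn, with the same $t$. Each time we ask for volumes much larger than all those in the preceding compact families. This makes the volumes distinct and as large as desired.
\end{proof}

To deduce the Main Theorem, approximate a given metric on $M$ by an admissible one. Identify collars of the manifolds $M_\alpha$ with a collar of $M$, extend the collar metric to each $M_\alpha$, and apply Theorem \ref{precise}.

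\end{document}
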